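# Every quantization of a closed symplectic manifold is Berezin–Toeplitz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Stone–von Neumann theorem for closed symplectic manifolds. Any quantization satisfying the von Neumann and Dirac axioms, with errors $O(\hbar)$ and $O(\hbar^2)$, is unitarily equivalent modulo $O(\hbar)$ to a Berezin–Toeplitz quantization on the lowest Landau level of a Hilbert bundle. The bundle is a complete invariant. This disproves a conjecture of Ioos, Kazhdan and Polterovich and replaces it by a full classification. We also determine the sets of Planck constants over which a second-order quantization exists. In particular, $\hbar$ can range over $(0,1]$ if and only if the symplectic form vanishes on $\pi_2$. Finally, on a simply connected manifold, the star product and the dimension determine a quantization to all orders.

## 1. Introduction

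Măntoiu, Purice and Richard [MPR] start from magnetic coherent states, construct a positive quantization, and verify the axioms of Rieffel, von Neumann and Dirac. On a closed phase space we go in the opposite direction. From the axioms alone we construct coherent states, a magnetic connection and a Bargmann transform.

### 1.1 Definitions

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$, with volume form $\omega^n/n!$. Our conventions are $\iota_{X_f}\omega=df$ and $\{f,g\}=X_fg$.

Let $I\subset(0,1]$ have $0$ in its closure. All statements concern sufficiently small $\hbar\in I$, and we usually omit the index $\hbar$. The symbols $O$ and $o$ refer to operator norms and are uniform over $M$. If functions $f,g$ occur, they include factors $\|f\|_{C^r},\|g\|_{C^r}$ for some $r$.

A **quantization over $I$** consists of nonzero Hilbert spaces $H_\hbar$, of any dimension, and unital, $*$-preserving linear maps $Q_\hbar:C^\infty(M)\to B(H_\hbar)$ such that $Q(f)=O(1)$ and
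$$Q(f)Q(g)=Q(fg)+O(\hbar),\tag{Q1}$$
$$[Q(f),Q(g)]=i\hbar Q(\{f,g\})+O(\hbar^2).\tag{Q2}$$

It has **second order** if there are bidifferential operators $C_1,C_2$ with
$$Q(f)Q(g)=Q\big(fg+\hbar C_1(f,g)+\hbar^2C_2(f,g)\big)+o(\hbar^2).$$
It has **infinite order** if such an expansion holds to all orders. The series $fg+\sum\hbar^jC_j(f,g)$ is then its star product.

Two families $Q,Q'$ are **equivalent** if there are unitaries $U_\hbar$ with $UQ(f)U^*-Q'(f)=O(\hbar)$.

An **admissible bundle** is a family of nonzero Hilbert bundles $E_\hbar\to M$ with unitary connections of curvature
$$\Theta=-i\omega/\hbar+O(1).$$
Transition functions and connection forms are smooth in operator norm. Two admissible bundles are **boundedly isomorphic** if there are unitary bundle isomorphisms $u_\hbar$ with $\nabla u=O(1)$.

Fix a compatible almost complex structure $J$. On $L^2(M,E)$ put
$$N=\hbar(\nabla^{0,1})^*\nabla^{0,1},\qquad \Pi=1_{[0,1/2]}(N),\qquad T^E(f)=\Pi f\Pi .$$
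We regard $T^E(f)$ as an operator on the lowest Landau level $\operatorname{ran}\Pi$. The map $T^E$ is completely positive. If $M$ is Kähler and $E$ is holomorphic of finite rank, with its Chern connection, the Bochner–Kodaira inequality gives $\operatorname{ran}\Pi=H^0(M,E)$. Then $T^E$ is the usual Berezin–Toeplitz quantization.

### 1.2 Results

**Theorem A (classification).**

(a) For every admissible $E$, the map $T^E$ differs from a quantization by $O(\hbar)$.

(b) Every quantization is equivalent to $T^E$ for some admissible $E$. The space $H$ is finite-dimensional exactly when $E$ has finite rank, and then
$$\dim H=(1+o(1))\operatorname{rank}E\cdot\operatorname{vol}(M)/(2\pi\hbar)^n .$$

(c) $T^E$ and $T^{E'}$ are equivalent if and only if $E$ and $E'$ are boundedly isomorphic. For bounded rank, this holds if and only if $E_\hbar\cong E'_\hbar$ topologically for all small $\hbar$.

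**Theorem B (existence).** A second-order quantization over $I$ exists if and only if there is a closed real $2$-form $\beta$ such that
$$\exp\Big(i\int_{S^2}\sigma^*(\omega/\hbar+\beta)\Big)\longrightarrow1\qquad(\hbar\to0,\ \hbar\in I)\tag{1.1}$$
for every smooth $\sigma:S^2\to M$. In that case there is a completely positive one. It can be taken of infinite order if the convergence in (1.1) is $O(\hbar^\infty)$. In particular:

1. For $I=(0,1]$, one exists if and only if $\omega$ vanishes on $\pi_2(M)$.
2. For $I=\{1/k\}$, one exists if and only if $\omega/2\pi$ is integral on $\pi_2(M)$.
3. Every $(M,\omega)$ has a completely positive, finite-dimensional, infinite-order quantization along some sequence $\hbar_j\to0$.

**Theorem C (uniqueness to all orders).** Let $M$ be simply connected. Let $Q,Q'$ be infinite-order quantizations with the same star product and with $\dim H_\hbar=\dim H'_\hbar$. Then there are unitaries with $UQ(f)U^*-Q'(f)=O(\hbar^\infty)$.

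Proposition 6.1 gives the corresponding criterion for arbitrary $M$.

### 1.3 Previous results

*Uniqueness.* Ioos, Kazhdan and Polterovich [IKP] study finite-dimensional second-order quantizations with $\hbar=1/k$, remainder $O(\hbar^3)$, and $\|Q(f)\|=\|f\|_\infty+O(\hbar)$. Call such a quantization *minimal* if
$$\limsup\,(2\pi\hbar)^n\dim H/\operatorname{vol}(M)<2 .$$
They prove that minimal quantizations of $S^2$ and $T^2$ are equivalent to Berezin–Toeplitz quantizations. To my knowledge these are the only manifolds for which abstract quantizations had been classified. They conjecture that, on any closed symplectic manifold, two quantizations on spaces of equal dimension are equivalent. They also pose the problem of classification modulo higher powers of $\hbar$, which Theorem C addresses.

**Corollary D.** For quantizations in the sense of [IKP]:

1. The sequence $c_1(E_\hbar)\in H^2(M;\mathbb Z)$, for small $\hbar$, is a complete invariant of minimal quantizations. These exist only if $[\omega]/2\pi$ is integral.
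2. The conjecture holds on every closed surface when $\dim H=O(k)$. It also holds for minimal quantizations of $\mathbb{CP}^n$ with the Fubini–Study form.
3. The conjecture fails for minimal quantizations of $S^2\times S^2$. On an Enriques surface it fails even for two quantizations with the same star product.

*Existence.* Rieffel [Ri] asked for the cohomological obstructions to strict quantization. Li [Li] showed that there are none if Dirac's axiom is required only with error $o(\hbar)$. Hawkins [H2] therefore proposed a second-order axiom. He expected an integrality condition on $\pi_2(M)$ and proved an obstruction for $M=S^2$. (Our uniform remainders and bidifferential coefficients follow [IKP]; Hawkins does not assume them.) Fedosov [Fe] had obtained integrality conditions under an additional hypothesis on traces.

Constructions are known under integrality conditions on $M$ [KM, BMS, MM, ILMM]. Over an interval they are known for Kähler manifolds with $\omega|_{\pi_2}=0$ [H1], and for manifolds with $\pi_2=0$ and exact $\pi_1$ [NNP].

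The main new results are Theorems A and C and the necessity in Theorem B. The sufficiency adapts the covering construction of [H1] and the Toeplitz expansions of [ILMM, Ko]. We prove it directly because we need nonintegral classes. We assume no continuity at $\hbar>0$, so the obstruction also applies to continuous fields. Over an interval, we prove that our construction is a continuous field only when $\pi_1(M)$ is exact (Remark 5.4).

*Borrowed ideas.* The Gaussian average in §3 comes from von Neumann's uniqueness proof [vN]. The connection there is a non-formal relative of Fedosov's connection; compare also [CP]. Berry connections of coherent states are used in the physics of matrix geometries [IMM]. Section 2 adapts the spectral gap of [GU] and the comparison of [Tu].

We will often use the following fact.

**Polar decomposition.** Suppose $A^*A=1+o(1)$, $AA^*=1+o(1)$, and $AQ(f)-Q'(f)A=O(\varepsilon)$ for all $f$. Then the unitary $A(A^*A)^{-1/2}$ satisfies the same intertwining estimate. Indeed, $[A^*A,Q(f)]=O(\varepsilon)$, and $(A^*A)^{-1/2}$ is a power series in $A^*A-1$. In the same way, polar decomposition of bundle maps preserves bounds on covariant derivatives.

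## 2. Landau levels

Put $h=\sqrt\hbar$. By Nash's theorem, embed $M$ isometrically in $\mathbb R^d$ for the metric $\omega(\cdot,J\cdot)$. Let $y_j$ be the coordinates and $e_j$ the standard basis, and extend the dot product complex-bilinearly. At $x\in M$, write $\xi^T$ for the tangential part of $\xi\in\mathbb R^d$, and put $\omega_x(\xi,\eta)=\omega(\xi^T,\eta^T)$. Define
$$Z_j=\tfrac12(e_j^T+iJe_j^T),\qquad p_{jk}=Z_j\cdot\bar Z_k .$$
The $Z_j$ form a Parseval frame of $T^{0,1}M$, so $\sum_kp_{jk}Z_k=Z_j$.

Let $E$ be admissible. Put
$$a_j=h\nabla_{Z_j},\qquad \hat f=f+i\hbar\nabla_{X_f},\qquad \|s\|_1^2=\|s\|^2+\hbar\|\nabla s\|^2 .$$
Then $N=\sum a_j^*a_j$. Its principal symbol is scalar, so self-adjointness and elliptic regularity hold as in finite rank. Write $O_1(\varepsilon)$ for an operator $B$ with $\|Bs\|\le C\varepsilon\|s\|_1$. The curvature hypothesis gives
$$[a_j,a_k]=O_1(h),\qquad [a_j,a_k^*]=p_{jk}+O_1(h),\tag{2.1}$$
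$$[\hat f,a_j]=O_1(\hbar),\qquad[\hat f,\hat g]=i\hbar\widehat{\{f,g\}}+O(\hbar^2).\tag{2.2}$$
By (2.1), $\|s\|_1^2$ is uniformly comparable to $\langle s,(1+N)s\rangle$.

**Lemma 2.1.** The spectrum of $N$ lies in $[0,C\hbar]\cup[3/4,\infty)$. Moreover,
$$[\hat f,\Pi]=O(\hbar),\qquad \hat f\Pi=T^E(f)+O(\hbar),\qquad[f,\Pi]=O(h).\tag{2.3}$$

*Proof.* Let $m_1^2=\sum\|a_js\|^2$ and $m_2^2=\sum\|a_ja_ks\|^2$. By (2.1),
$$\begin{aligned}\|Ns\|^2&=\sum\langle a_ka_js,a_ja_ks\rangle+\sum\langle a_js,[a_j,a_k^*]a_ks\rangle\\&\ge m_2^2+m_1^2-Ch\big(m_2\|s\|+m_1m_2+m_1^2\big).\end{aligned}$$
Thus $N^2\ge(1-Ch)N-C\hbar$, which gives the gap.

For real $f$, (2.2) gives
$$\langle\hat fs,Nt\rangle-\langle Ns,\hat ft\rangle=O(\hbar)\|s\|_1\|t\|_1.$$
Hence $[\hat f,(N-\lambda)^{-1}]=O(\hbar)$ on $|\lambda|=1/2$, and contour integration gives the first estimate in (2.3).

The gap gives $a_j\Pi=O(h)$. Together with its adjoint, this gives $\Pi\nabla_v\Pi=O(1)$ for every vector field $v$, and the second estimate follows. The third follows from $(\hat f-f)\Pi=O(h)$. ∎

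**The flat model.** Near $x$, use the coordinates $z\mapsto\exp_x(hz)$ and trivialize $E$ by radial parallel transport. Normalize $L^2$ norms by the Jacobian. In this gauge the connection form is a radial integral of the curvature. The rescaled connection therefore differs by $O(h(1+|z|^2))$ from
$$\nabla^0=d-\tfrac i2\omega_x(z,dz).$$
The corresponding Landau operator $N^0$ on $L^2(T_xM;E_x)$ has spectrum $\{0,1,2,\dots\}$. The projection $\Pi^0$ onto its null space has the Bargmann kernel
$$(2\pi)^{-n}e^{-|z-w|^2/4}e^{i\omega_x(w,z)/2}.\tag{2.4}$$
Let $1_R$ be the indicator of $\{|z|\le R\}$.

**Lemma 2.2.**

(a) For fixed $R$, we have $1_R(\Pi-\Pi^0)1_R=o(1)$.

(b) Let $A$ be a bounded operator on $L^2(M,E)$ with $[A,y_j]=O(h)$. If $1_RA1_R=o(1)$ for each fixed $R$, uniformly in $x$, then $A=o(1)$.

*Proof.* (a) Let $s$ be a unit vector supported in $|z|\le R$, and put $t=(N^0-\lambda)^{-1}s$ with $|\lambda|=1/2$. Let $\chi$ be a cutoff at a fixed scale $\rho\gg R$. Comparing quadratic forms gives
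$$(N-\lambda)\chi t=s+O(1/\rho)+o(1)$$
in the norm dual to $\|\cdot\|_1$. Apply $(N-\lambda)^{-1}$ and integrate in $\lambda$. Let $\hbar\to0$ and then $\rho\to\infty$.

(b) Take a real $\chi\in C_c^\infty(\mathbb R^d)$ with $\int\chi^2=1$, and put $\chi_p=\chi(y/(Rh)-p)$. Then
$$\int\chi_pA\chi_p\,dp=(2\pi)^{-d}\int|\hat\chi(\eta)|^2e^{i\eta\cdot y/(Rh)}Ae^{-i\eta\cdot y/(Rh)}\,d\eta .$$
The left side is $o(1)$ for fixed $R$. The right side is $A+O(1/R)$. ∎

Define **peak sections** $S_x:E_x\to L^2(M,E)$ by
$$(S_xe)(y)=(2\pi\hbar)^{-n/2}\chi(\varrho)e^{-\varrho^2/4\hbar}\tau_{yx}e .$$
Here $\varrho=\operatorname{dist}(x,y)$, $\chi$ is a fixed cutoff equal to $1$ near $0$, and $\tau_{yx}$ is parallel transport along the short geodesic.

**Lemma 2.3.** We have $S_x^*S_x=1+o(1)$, $(1-\Pi)S_x=O(h)$, and $\|T^E(f)\|=\|f\|_\infty+O(\hbar)$. With $\nabla S$ denoting the covariant derivative in $x$,
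$$(\hat f-f(x))S_x+i\hbar\nabla_{X_f}S_x=O(\hbar).\tag{2.5}$$

*Proof.* The flat model gives the first assertion and $a_jS_x=O(h)$. The second assertion then follows from the gap.

At a maximum $x$ of a real function $f$, we have $(f-f(x))S_x=O(\hbar)$. Testing on $\Pi S_xe$ gives the norm estimate. For complex $f$, apply this to $\operatorname{Re}(e^{i\theta}f)$.

For (2.5), take $f$ real and move $x$ and $y$ simultaneously along $X_f$. The derivative of $\varrho^2$ is $O(\varrho^2)$. The variation field of the connecting geodesic $\gamma$ is $v=X_f+O(\varrho)$. The covariant derivative of $\tau_{yx}$ is the parallel-transported integral of $\Theta(\dot\gamma,v)$, which equals
$$\tfrac i\hbar(f(y)-f(x))\tau_{yx}+O(\varrho^2/\hbar+\varrho).$$
So the left side of (2.5) is bounded pointwise by $O(\hbar+\varrho^2)$ times the normalized Gaussian. ∎

**Proof of Theorem A(a).** By Lemma 2.3, $\Pi\ne0$. Put $Q^E(f)=\Pi\hat f\Pi=T^E(f)+O(\hbar)$. The last estimate in (2.3) gives (Q1). The first gives $Q^E(f)Q^E(g)=\Pi\hat f\hat g\Pi+O(\hbar^2)$, so (2.2) gives (Q2). ∎

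## 3. The coherent states of an abstract quantization

Let $Q$ be any quantization. For $x\in\mathbb R^d$ define
$$Y_j=Y_j(x)=\frac{Q(y_j)-x_j}h,\qquad W(\xi)=W_x(\xi)=e^{i\xi\cdot Y},$$
$$G_x=\int_{\mathbb R^d}\varphi(\xi)W_x(\xi)\,d\xi,\qquad\varphi(\xi)=2^n(4\pi)^{-d/2}e^{-|\xi|^2/4}.$$
The operator $G_x$ is self-adjoint. Let $\|\psi\|_{x,l}$ be the sum of $\|w(Y)\psi\|$ over all words $w$ of length at most $l$.

Extend functions on $M$ to $C_c^\infty(\mathbb R^d)$ by making them constant in the normal directions near $M$ and applying a fixed cutoff. Taylor's formula and (Q1) give, for any $f\in C_c^\infty(\mathbb R^d)$ and bounded $x$,
$$\|(Q(f|_M)-f(x))\psi\|=O(h)\|\psi\|_{x,1}.\tag{3.1}$$
If $r\in C^\infty(M)$ and $dr$ vanish at $x\in M$, then $r=\sum r_{jk}(y_j-x_j)(y_k-x_k)$, and so
$$\|Q(r)\psi\|=O(\hbar)\|\psi\|_{x,2}.\tag{3.2}$$

On families of operators parametrized by $x\in M$, define the derivation
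$$\delta_fF=X_fF+(i\hbar)^{-1}[Q(f),F].$$
By (Q2), with $g_k=\{f,y_k\}$,
$$\delta_fY_k=h^{-1}\big(Q(g_k)-g_k(x)\big)+O(h),\tag{3.3}$$
and the remainder is independent of $x$.

### 3.1 Square-function estimates

Let $\mathcal F$ be the class of families $F_x=\int e^{-i\xi\cdot x/h}K(\xi)\,d\xi$, where $K$ is independent of $x$ and $\|K(\xi)\|\le Ce^{-|\xi|^2/8}$ uniformly in $\hbar$. This class is closed under adjoints. Its members satisfy
$$F_x=O(1),\qquad h^{-d}\!\int_{\mathbb R^d}\!\|F_x\psi\|^2dx\le C'\|\psi\|^2,\qquad\hbar^{-n}\!\int_M\!\|F_x\psi\|^2dx\le C'\|\psi\|^2.\tag{3.4}$$
Indeed, Plancherel's theorem bounds $u\mapsto F_{hu}\psi$ in every Sobolev space on $\mathbb R^d$. For the last inequality, apply Sobolev's inequality on unit cubes, and note that $M$ meets a cube of side $h$ in volume $O(\hbar^n)$.

**Lemma 3.1.** The operators $W(\xi)$ are bounded for $\|\cdot\|_{x,1}$ and $\|\cdot\|_{x,2}$ by a polynomial in $|\xi|$. The families $G$, $Y_jG$ and $Y_kY_jG$ belong to $\mathcal F$. The family $\delta_fG$ satisfies the first and third bounds in (3.4).

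*Proof.* For an operator $B$ independent of $x$, the operator $B(\xi)=W(\xi)BW(-\xi)$ is also independent of $x$. We have
$$W(\xi)Y_jW(-\xi)=Y_j+R_j(\xi),\qquad\partial_jW(\xi)=i\big(Y_j+\bar R_j(\xi)\big)W(\xi),\tag{3.5}$$
where
$$R_j(\xi)=i\int_0^1[\xi\cdot Y,Y_j](s\xi)\,ds,\qquad \bar R_j(\xi)=\int_0^1R_j(s\xi)\,ds.$$

Call $B$ *tame* if $B$ and all $[Y_j,B]$ are $O(1)$. By (Q2), the operators $Q(f)$ and $[Y_j,Y_k]$ are tame. For tame $B$, (3.5) shows that $B(\xi)$, $[Y_j,B(\xi)]$ and $\partial_jB(\xi)$ are polynomially bounded. The same therefore holds for $R_j$ and $\bar R_j$. This proves the first assertion.

Substituting $Y_jW=-i\partial_jW-\bar R_jW$ and integrating by parts gives
$$\int\varphi(\xi)b(\xi)Y_jW(\xi)\,d\xi\in\mathcal F\tag{3.6}$$
whenever $b$ is independent of $x$ and $b,\partial b$ are polynomially bounded. In particular, $Y_jG=\int\varphi b_jW\,d\xi$ with $b_j=-i\xi_j/2-\bar R_j$. Writing $Y_kb_j=b_jY_k+[Y_k,b_j]$ and using (3.6) again gives $Y_kY_jG\in\mathcal F$.

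In (3.3), write $g_k(y)-g_k(x)=\sum_jg_{kj}(x,y)(y_j-x_j)$. Cut off $g_{kj}$ in $x$ away from $M$ and expand it in a Fourier series in $x$. The coefficients decrease rapidly in $C^\infty(M)$. By (Q1),
$$\delta_fY_k=\sum_m\epsilon_m(x)\Big(\sum_jB_{mj}Y_j+B_m\Big).$$
Here $|\epsilon_m|=1$, the $B_{mj}$ are tame, the $B_m$ are bounded, all these operators are independent of $x$, and their bounds are summable in $m$. Insert this in
$$\delta_fW(\xi)=i\int_0^1W(s\xi)(\xi\cdot\delta_fY)W((1-s)\xi)\,ds.\tag{3.7}$$
By (3.5) and (3.6), $\delta_fG=\sum\epsilon_mF^{(m)}$, where the $F^{(m)}\in\mathcal F$ have summable bounds. ∎

### 3.2 The projections

**Lemma 3.2.** For $x\in M$ put $P_x=1_{(1/2,\infty)}(G_x)$. Then
$$P=G+o(1),\qquad\|P\psi\|_{x,2}\le C\|\psi\|,\qquad\delta_fP=O(1),\qquad P\ne0 .$$
Locally uniformly in $\xi,\eta$,
$$\begin{aligned}W(\xi)W(\eta)P&=e^{i\omega_x(\xi,\eta)/2}W(\xi+\eta)P+o(1),\\ PW(\xi)P&=e^{-|\xi^T|^2/4}P+o(1).\end{aligned}\tag{3.8}$$

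*Proof.* Write $\approx$ for equality on vectors $\psi$ up to $O(h)\|\psi\|_{x,2}$, with constants polynomial in $\xi,\eta$. By (Q2) and (3.1), $[\xi\cdot Y,\eta\cdot Y]\approx-i\omega_x(\xi,\eta)$. Hence $\eta\cdot R(\xi)\approx\omega_x(\xi,\eta)$. By (3.2), $\nu\cdot Y\approx0$ for $\nu$ normal to $M$ at $x$. Also,
$$\tfrac d{dt}W(t\xi)W(t\eta)=i\big((\xi+\eta)\cdot Y+\eta\cdot R(t\xi)\big)W(t\xi)W(t\eta).$$
Duhamel's formula and Lemma 3.1 therefore give
$$W(\xi)W(\eta)\approx e^{i\omega_x(\xi,\eta)/2}W(\xi+\eta),\qquad W(\xi)\approx W(\xi^T).$$
Thus $G\approx(2\pi)^{-n}\int_{T_xM}e^{-|\xi|^2/4}W(\xi)\,d\xi$. Von Neumann's Gaussian integration, which uses only the Weyl relations, now gives
$$GW(\xi)G\approx e^{-|\xi^T|^2/4}G.$$

Apply this with $\xi=0$ to vectors $G\psi$. By Lemma 3.1, $G^3=G^2+O(h)$. Hence the spectrum of $G$ is within $o(1)$ of $\{0,1\}$, and $P=G+o(1)$. Since $P=GB$ with $\|B\|\le2$, we get the bound on $\|P\psi\|_{x,2}$, and then (3.8). The Riesz formula shows that $P$ is smooth in $x$ and that $\delta_fP=O(1)$.

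It remains to prove $P\ne0$. For a unit vector $\psi$, Plancherel's theorem gives
$$h^{-d}\int_{\mathbb R^d}\|G_x\psi\|^2dx=(2\pi)^d\|\varphi\|_2^2.$$
The same integral of $\|G_x\psi\|_{x,2}^2$ is bounded. So there are $x\in\mathbb R^d$ and a unit vector $\psi'$ with $\|\psi'\|_{x,2}\le C$.

The point $x$ is bounded because $Q(y_j)=O(1)$. Choose finitely many smooth functions vanishing on $M$ whose absolute values have sum at least $\operatorname{dist}(\cdot,M)$ on a large ball. Applying (3.1) to them gives $\operatorname{dist}(x,M)=O(h)$. After increasing $C$, we may take $x\in M$.

Suppose $P$ vanishes at some point, along a sequence $\hbar\to0$. By connectedness it vanishes everywhere, so $G=o(1)$ on $M$. The functions $F(\xi)=\langle\psi',W_x(\xi)\psi'\rangle$ on $T_xM\cong\mathbb R^{2n}$ are uniformly Lipschitz, and $F(0)=1$. For each $z$,
$$(2\pi)^{-n}\int e^{-i\xi\cdot z}e^{-|\xi|^2/4}F(\xi)\,d\xi=\langle\psi',G_{\exp_x(hz)}\psi'\rangle+o(1)\to0 .$$
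By Arzelà–Ascoli and Fourier uniqueness, a subsequence of the $F$ tends locally uniformly to $0$. This contradicts $F(0)=1$. ∎

### 3.3 The connection

Let $E\subset M\times H$ be the bundle with fibres $E_x=\operatorname{ran}P_x$. For $v\in T_xM$ put $\alpha_v(y)=Jv\cdot(y-x)$. This function vanishes at $x$, and $X_{\alpha_v}(x)=v$. Define unitary connections on $M\times H$ and on $E$ by
$$D_v=\partial_v+(i\hbar)^{-1}Q(\alpha_v)=\partial_v-ih^{-1}Jv\cdot Y,\qquad\nabla=PD .$$
At $x$, the action of $D_v$ on operator families is $\delta_{\alpha_v}$. Thus $DG$ and $DP$ are $O(1)$.

**Lemma 3.3.** The bundle $E$ is admissible. For bounded $z$, parallel transport from $x$ to $\exp_x(hz)$ is
$$\tau_z=W_x(Jz)P_x+O(h).\tag{3.9}$$

*Proof.* Regard $\alpha$ as a $1$-form with values in $C^\infty(M)$. By (Q2), the curvature of $D$ is
$$\Theta^D(v,w)=(i\hbar)^{-1}Q(\rho)+O(1),\qquad\rho=d\alpha(v,w)+\{\alpha_v,\alpha_w\}.\tag{3.10}$$
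At $y=x$ the two terms of $\rho$ equal $2\omega(v,w)$ and $-\omega(v,w)$. So $\rho(x)=\omega(v,w)$.

For vector fields $v,w$, the fields $\tilde v=(v,X_{\alpha_v})$ on $M\times M$ are tangent to the diagonal. So is
$$[\tilde v,\tilde w]-\widetilde{[v,w]}=(0,X_\rho).$$
Hence $d\rho(x)=0$. The curvature of $\nabla$ is
$$\Theta(v,w)=P\Theta^D(v,w)P+P[D_vP,D_wP]P.\tag{3.11}$$
By (3.2), it equals $-i\omega(v,w)/\hbar+O(1)$.

Let $s(t)$ be a parallel unit section along $\gamma(t)=\exp_x(thz)$. Then $D_{\dot\gamma}s=(D_{\dot\gamma}P)s=O(h)$. We have
$$Y(\gamma(t))=Y(x)-tz+O(h),\qquad J\dot\gamma/h=Jz+O(h),\qquad Jz\cdot z=0.$$
Since $\|s(t)\|_{x,1}=O(1)$, it follows that $\dot s=iJz\cdot Y(x)s+O(h)$. This proves (3.9). ∎

## 4. Proof of Theorem A

### 4.1 Part (b)

Let $E$ be the bundle of §3. Define the Bargmann transform
$$V:H\to L^2(M,E),\qquad(V\psi)(x)=(2\pi\hbar)^{-n/2}P_xG_x\psi .$$
By Lemma 3.1,
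$$V=O(1),\qquad y_jV-VQ(y_j)=O(h).\tag{4.1}$$

*Step 1: $\hat fV-VQ(f)=O(\hbar)$.* On $H$-valued functions let $L_f=Q(f)+i\hbar X_f$. At $x$,
$$L_f=f(x)+i\hbar D_{X_f}+Q(r),\qquad r=f-f(x)-\operatorname{grad}f(x)\cdot(y-x).$$
By (3.2), $\hat f=PL_f+O(\hbar)$ on sections of $E$. For constant $\psi$,
$$L_f(PG\psi)=PGQ(f)\psi+i\hbar\big((\delta_fP)G+P\delta_fG\big)\psi .$$
Lemmas 3.1 and 3.2 give the claim. Taking adjoints also gives $[V^*V,Q(f)]=O(\hbar)$.

*Step 2: $VV^*=\Pi+o(1)$.* In the rescaled radial gauge at $x$, the kernel of $VV^*$ is $(2\pi)^{-n}\tau_z^*\tau_w+o(1)$, locally uniformly. By (3.8) and (3.9), this is the kernel (2.4) up to $o(1)$. Both $VV^*$ and $\Pi$ commute with $y_j$ up to $O(h)$. Lemma 2.2 proves the claim.

*Step 3: $V^*V=1+o(1)$.* By Step 2, the spectrum of $V^*V$ is within $o(1)$ of $\{0,1\}$. Let $q=1_{[0,1/2]}(V^*V)$. By Step 1 and the Riesz formula, $[q,Q(f)]=O(\hbar)$.

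For a unit vector $e\in E_x$, (3.8) and (3.9) give
$$\|P_{\exp_x(hz)}e\|=e^{-|z|^2/4}+o(1).$$
Integrating over large balls gives $\|Ve\|\ge1-o(1)$, and hence $qe=o(1)$. Thus $qG_x=o(1)$ uniformly on $M$.

Suppose $q\ne0$ along a sequence. Then $qQ(\cdot)q$ is a quantization on $\operatorname{ran}q$ along that sequence. By Duhamel's formula, its Gaussian average is $qG_xq+o(1)=o(1)$. This contradicts Lemma 3.2. So $q=0$.

The operator $\Pi V:H\to\operatorname{ran}\Pi$ is therefore unitary up to $o(1)$. By (2.3) and Step 1,
$$T^E(f)\Pi V=\Pi\hat fV+O(\hbar)=\Pi VQ(f)+O(\hbar).$$
Its polar part is the required equivalence. The dimension statement follows by taking traces in
$$V^*V=(2\pi\hbar)^{-n}\int_MG_xP_xG_x\,dx.\qquad∎$$

### 4.2 Part (c)

Suppose $E,E'$ are boundedly isomorphic, and identify them. Then $a_j'-a_j=O(h)$, so the resolvent formula gives $\Pi'-\Pi=O(h)$. Also $\hat f'-\hat f=O(\hbar)$. By (2.3), the polar part of $\Pi'\Pi$ is an equivalence.

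For the converse we identify the coherent states of $Q^E$.

**Lemma 4.1.** For $Q=Q^E$, we have $G_x\Pi=S_xS_x^*+o(1)$.

*Proof.* Let $\psi\in\operatorname{ran}\Pi$ satisfy $\|\psi\|_{x,1}=O(1)$. By (2.3), $(y_j-x_j)\psi=O(h)$. Cutting off smoothly at $|z|\sim R$ gives a section $\psi_R=\psi+O(1/R)$ with $\|\psi_R\|_1=O(1)$ and $a_j\psi_R=O(1/R)+o(1)$. The flat gap gives
$$(1-\Pi^0)\psi_R=O(1/R)+o(1).$$

Let $f=\xi\cdot(y-x)$. By (2.3) and Duhamel's formula, $W(\xi)\psi=e^{i\hat f/h}\psi+o(1)$. On bounded $z$-sets,
$$i\hat f/h=i\xi\cdot z+\nabla^0_{J\xi^T}+O_1(h).$$
A second use of Duhamel's formula gives $e^{i\hat f/h}\psi_R=W^0(\xi)\psi_R+o(1)$, where $W^0(\xi)=\exp(i\xi\cdot z+\nabla^0_{J\xi^T})$ is the flat magnetic translation.

On $\operatorname{ran}\Pi^0$ these translations form the Bargmann–Fock representation tensored with $E_x$. There $\int\varphi W^0d\xi$ is the projection onto the vacuum space $e^{-|z|^2/4}E_x$. Letting $\hbar\to0$ and then $R\to\infty$ gives
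$$G_x\psi=S_xS_x^*\psi+o(1).$$
Apply this to the ranges of $G_x$ and of $\Pi S_x$. Extending $G_x$ by zero, we obtain $G_x=S_xS_x^*G_x+o(1)$ and $G_xS_x=S_x+o(1)$. These two estimates prove the lemma. ∎

Now let $U$ be an equivalence from $T^E$ to $T^{E'}$, and put $u_x=S_x'^*U\Pi S_x$. Since $UY_jU^*=Y_j'+O(h)$, we have $UG_xU^*=G_x'+o(1)$. By Lemma 4.1, $u_x$ is unitary up to $o(1)$. By (2.5) and (2.3), for real $f$,
$$i\hbar\nabla_{X_f}u=S_x'^*\big(\hat f'U\Pi-U\Pi\hat f\big)S_x+O(\hbar)=O(\hbar).$$
The fields $X_{y_j}$ span $TM$, so $\nabla u=O(1)$. The polar part of $u$ is a bounded isomorphism.

Finally, suppose the ranks are bounded. Choose line bundles $L_\hbar$ with curvature $-i\omega/\hbar+O(1)$, by taking integral classes at bounded distance from $[\omega]/2\pi\hbar$. After tensoring with $L_\hbar^{-1}$, our bundles have bounded curvature.

Radial gauges on a fixed finite cover, together with a partition of unity, give isometric embeddings $\iota$ into a fixed trivial bundle, with $\nabla\iota=O(1)$. The projections $\iota\iota^*$ are uniformly Lipschitz. By Arzelà–Ascoli, each is within $1/2$ of one of finitely many fixed smooth projections $p$. The polar part of $p\iota$ is a bounded isomorphism onto $\operatorname{ran}p$. Among finitely many fixed bundles, topological isomorphism implies bounded isomorphism. ∎

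## 5. Proof of Theorem B

### 5.1 Necessity

**Proposition 5.1.** If $Q$ has second order, the bundle of §3 has curvature
$$\Theta=-i(\omega/\hbar+\beta)+o(1),$$
where $\beta$ is a smooth, real, scalar $2$-form independent of $\hbar$.

*Proof.* Call a family *asymptotically scalar* if it equals $c(x)P_x+o(1)$, with $c$ smooth and independent of $\hbar$. We examine the two terms of (3.11).

Since $Y_jP=(W(te_j)-1)P/(it)+O(t)$ uniformly in $\hbar$, (3.8) gives
$$PY_jY_kP=\tfrac12\big(e_j^T\cdot e_k^T-i\omega_x(e_j,e_k)\big)P+o(1).\tag{5.1}$$

The remainder in (3.10) is now
$$-Q\big(C_2(\alpha_v,\alpha_w)-C_2(\alpha_w,\alpha_v)\big)+o(1).$$
By (3.1), its compression by $P$ is asymptotically scalar. For $r=\rho-\rho(x)$, the product expansion gives
$$\hbar^{-1}Q(r)=\sum Q(r_{jk})Y_jY_k+Q(c_x)+o(1),$$
where $r_{jk}$ and $c_x$ are smooth in $(x,y)$ and independent of $\hbar$. By (3.1), (5.1) and the bound $Y_jY_kP=O(1)$, this compression is also asymptotically scalar.

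For the second term of (3.11), the Riesz formula and $G=P+o(1)$ give
$$(D_vP)P=(1-P)(D_vG)P+o(1).$$
Take $f=\alpha_v$ in (3.3). By (3.2), $D_vY_k\approx\operatorname{grad}g_k(x)\cdot Y$. Put $A_v\xi=\sum\xi_k\operatorname{grad}g_k(x)$. Then (3.7) gives
$$(D_vG)P=\int\varphi\,(A_v\xi\cdot\partial_\xi)W\,d\xi\,P+O(h)=\int\varphi_vW\,d\xi\,P+O(h),$$
where $\varphi_v=-\operatorname{div}(\varphi A_v\xi)$. Consequently,
$$P(D_vP)(D_wP)P=\iint\varphi_v(\xi)\varphi_w(\eta)\,PW(-\xi)(1-P)W(\eta)P\,d\xi\,d\eta+o(1).$$
This is asymptotically scalar by (3.8). The resulting form $\beta$ is real because $\Theta$ is skew-adjoint and $P\ne0$. ∎

Let $\sigma:S^2\to M$ be smooth. Sweep out the sphere by based loops, starting and ending with the constant loop. The logarithmic derivative of their holonomy is a parallel-transported integral of the curvature. Its scalar part integrates to the phase in (1.1), up to inversion. The rest contributes $o(1)$, since parallel transport is unitary. The initial and final holonomies are the identity on a nonzero space. This proves (1.1).

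If $\sigma$ bounds a small $3$-ball, then $\int\sigma^*\omega=0$, so $\int\sigma^*\beta\in2\pi\mathbb Z$. Being small, this integral is zero. Hence $d\beta=0$, and necessity is proved.

### 5.2 Expansions to all orders

Suppose $E$ has curvature exactly $-i(\omega/\hbar+\beta_\hbar)$, where $\beta_\hbar$ is bounded in a fixed finite-dimensional space of closed real forms.

An *expression* is a finite sum of words in $h$, smooth functions, $a_j$ and $a_j^*$. We allow coefficients polynomial in $\beta_\hbar$. Let $\mathcal P$ be the algebra of expressions. It contains $h\nabla_v$ for every vector field $v$. The commutation relations give
$$[a_j,f],\quad[a_j,a_k],\quad[a_j,a_k^*]-p_{jk}\quad\in h\mathcal P.\tag{5.2}$$
The form $\beta_\hbar$ enters these relations only with a factor $h^2$. The relations respect the parity for which $h,a_j,a_j^*$ are odd.

Every expression $A$ satisfies $A\Pi=O(1)$. To see this, let $m_l$ be the maximum of $\|w\Pi\|$ over words in $a_j,a_j^*$ of length at most $l$. It is finite by elliptic regularity. For such a word, $[N,w]$ has length at most $l+1$. Apply $\|s\|_1^2\le C\langle s,(1+N)s\rangle$ to $s=w\Pi\psi$. This gives $m_{l+1}^2\le Cm_lm_{l+1}$, and the claim follows by induction.

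Put $\Lambda=[N,\cdot\,]$. The *weight* of a word is its number of letters $a^*$ minus its number of letters $a$. By (5.2), a word $w$ of weight $m$ satisfies $\Lambda w-mw\in h\mathcal P$.

**Lemma 5.2.** Given $A\in\mathcal P$ and $k\ge1$, there is a finite decomposition $A=\sum_{m\in\mathbb Z}A_m$ with the following properties.

- Each $A_m$ is a polynomial in $\Lambda$ applied to $A$, and $(\Lambda-m)^rA_m\in h^k\mathcal P$ for some $r$.
- Modulo $h\mathcal P$, the expression $A_m$ is the part of $A$ of weight $m$.
- The operators $\Pi A_m\Pi$ for $m\ne0$, $(1-\Pi)A_0\Pi$, and $A_m\Pi$ for $m<0$ are $O(h^k)$.

*Proof.* Each expression is sent into $h\mathcal P$ by a product of factors $\Lambda-m$. Iterating gives
$$\prod_{|m|\le L}(\Lambda-m)^rA\in h^k\mathcal P$$
for large $L,r$. Write $1=\sum\pi_m(t)$, where the polynomial $\pi_m$ is divisible by $(t-m')^r$ for all $m'\ne m$ with $|m'|\le L$. Then $A_m=\pi_m(\Lambda)A$ has the first two properties.

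Let $q$ be a spectral projection of $N$ on which $|N-m|\ge1/2$, and let $X=X\Pi$. Then
$$qX=(N-m)^{-1}q\big((\Lambda-m)X+XN\Pi\big).$$
Since $N\Pi=o(1)$, it follows that
$$\|qX\|\le3\|q(\Lambda-m)X\|.\tag{5.3}$$
Apply this $r$ times to $X=A_m\Pi$, with $q=\Pi$, $1-\Pi$ and $1$ in the three respective cases. ∎

**Proposition 5.3.** If $\beta_\hbar\to\beta$, then $T^E$ is a second-order quantization. If $\beta_\hbar=\beta+O(\hbar^\infty)$, it has infinite order.

*Proof.* Fix $k$. Lemma 5.2 gives expressions $B_j$ and $g_0\in g+h\mathcal P$ such that
$$a_j\Pi=hB_j\Pi+O(h^k),\qquad\Pi g\Pi=g_0\Pi+O(h^k).\tag{5.4}$$
Modulo $h\mathcal P$, every expression is a sum of ordered words $(a^*)^\mu c\,a^\nu$, with $c$ a function. The first identity in (5.4) and its adjoint therefore give
$$\Pi A\Pi=T^E(c_0)+h\Pi A'\Pi+O(h^k)$$
for a function $c_0$ and an expression $A'$. By iteration,
$$\Pi A\Pi=T^E\Big(\sum_{l<k}h^lc_l\Big)+O(h^k).\tag{5.5}$$
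The procedure preserves parity. So only even powers of $h$ occur if $A$ is even.

Apply this to $A=fg_0$. It gives an expansion of $T^E(f)T^E(g)$ in powers of $\hbar$. The coefficients are bidifferential in $f,g$ and polynomial in $\beta_\hbar$. Since $fg_0\in fg+h\mathcal P$, the form $\beta_\hbar$ first contributes at order at least $h^3$. Thus $C_1$ does not depend on it. Replacing $\beta_\hbar$ by $\beta$ gives the stated expansions. In the infinite-order case, the coefficients do not depend on $k$, because $\|T^E(c)\|\to\|c\|_\infty$.

Finally, (5.5) gives $Q^E(f)=T^E(f)+\hbar T^E(c)+O(\hbar^2)$, with $c$ differential in $f$. Since commutators of Toeplitz operators are $O(\hbar)$, (Q2) passes from $Q^E$ to $T^E$. ∎

### 5.3 Sufficiency

Assume (1.1). The image of $\pi_2(M)$ in $H_2(M;\mathbb R)$ is discrete. Choose closed forms dual to a basis of it. Adding small multiples of these forms to $\beta$ gives $\beta_\hbar\to\beta$ such that $\omega/\hbar+\beta_\hbar$ has all spherical periods in $2\pi\mathbb Z$. The rate of convergence is that of (1.1).

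By the Hurewicz theorem, all periods of the lift of this form to the universal cover $\tilde M$ lie in $2\pi\mathbb Z$. So $\tilde M$ carries a Hermitian line bundle $L$ with curvature $-i(\omega/\hbar+\beta_\hbar)$. Let $E_x$ be the $\ell^2$ sum of the fibres of $L$ over the preimages of $x$.

In radial gauges, the connection form is the same scalar form on every sheet. Hence $E$ is a norm-smooth Hilbert bundle with the same scalar curvature. Proposition 5.3 supplies the quantization.

Statements 1 and 2 follow from (1.1), with $\beta=0$ for sufficiency.

For statement 3, work in the compact torus $H^2(M;\mathbb R)/2\pi H^2(M;\mathbb Z)$. By recurrence, choose $t_1=1$ and $t_{j+1}\ge2t_j$ such that $(t_{j+1}-t_j)[\omega]$ is within $e^{-t_j}$ of $0$. Then $t_j[\omega]$ converges to some $-[\beta]$ at rate $O(e^{-t_j})$. So there are line bundles on $M$ with curvature $-i(t_j\omega+\beta_j)$, where $\beta_j=\beta+O(e^{-t_j})$ are harmonic forms. Apply Proposition 5.3 with $\hbar_j=1/t_j$. ∎

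**Remark 5.4 (continuous fields).** The norm of any polynomial in the operators $T^E(f)$ converges to its classical value as $\hbar\to0$. So in cases 2 and 3 we obtain continuous fields of $C^*$-algebras over $I\cup\{0\}$.

The same holds in case 1, on an interval $[0,\hbar_0]$, if $\pi_1(M)$ is exact. Exact groups have property A [Oz]. After smoothing, this gives for each $\varepsilon>0$ real functions $\chi_i$ on $\tilde M$, with supports of uniformly bounded diameter, such that
$$\sum\chi_i^2=1,\qquad\sum|d\chi_i|^2\le\varepsilon^2.$$
Write the connection on $L$ as $d-i\theta/\hbar$, with $d\theta=\omega$. Deck translates of $\theta$ give primitives $\theta-d\rho_i$ that are uniformly bounded on $\operatorname{supp}\chi_i$. The isometry
$$s\mapsto\big(e^{i(1/\hbar'-1/\hbar)\rho_i}\chi_is\big)_i$$
commutes with functions. For $\hbar'$ near $\hbar$, it intertwines the two connections up to $O(\varepsilon)$, and hence also the two projections $\Pi$. The norm of a Toeplitz polynomial at $\hbar$ is therefore at most its norm at $\hbar'$ plus $O(\varepsilon)$. Symmetry gives continuity.

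## 6. Proof of Theorem C

Let $Q$ have infinite order. For $x\in M$ put
$$N_x=\tfrac12\Big(\sum Y_j^2-n\Big),\qquad\tilde P_x=1_{(-\infty,1/2]}(N_x).$$
We will show that $\tilde E=\operatorname{ran}\tilde P$ is a smooth bundle. Give it the Berry connection $\tilde P\,d$.

**Proposition 6.1.** Let $Q,Q'$ have the same star product. The curvatures of $\tilde E$ and $\tilde E'$ agree to every order with a common scalar form. The quantizations are unitarily equivalent modulo $O(\hbar^\infty)$ if and only if there are unitary isomorphisms $u:\tilde E\to\tilde E'$ with $\nabla u=O(\hbar^\infty)$.

*Proof.*

*Step 1: localized families.* Call a family $F_x$ of operators into $H$ *localized* if $w(Y)F_x=O(1)$ for every word $w$. Since $Q$ has infinite order, all iterated commutators of the $Y_j$ are $O(1)$. Hence $\|[N_x,w]\psi\|\le C\|\psi\|_{x,l}$ for words of length $l$. The identity $\sum\|Y_jw\psi\|^2=\langle w\psi,(2N_x+n)w\psi\rangle$ then gives
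$$\|\psi\|_{x,l+1}\le C\big(\|\psi\|_{x,l}+\|N_x\psi\|_{x,l}\big).$$
So $F$ is localized if and only if $N_x^iF_x=O(1)$ for all $i\ge0$. In particular, spectral projections of $N_x$ on bounded intervals are localized.

If $F$ is localized and $O(h^{2k})$, then every $w(Y)F$ is $O(h^k)$, because $\|wF\|^2\le\|F\|\,\|w^*wF\|$. This allows us to multiply the identities below by words.

*Step 2: universal expressions.* In this section an expression is a noncommutative polynomial in $Y$ and $h$ whose coefficients are smooth scalar functions of $x$. It is *universal* if it depends on $Q$ only through the star product. An identity written with $\doteq$ means that, for each $k$, the unspecified expressions can be chosen universally so that the identity holds up to $O(h^k)$ on localized families.

Taylor's formula and the product expansion give
$$Q(f)\sim f(x)+h\sum_jQ(f_j)Y_j-\sum_{l\ge1,\,j}\hbar^lQ(C_l(f_j,y_j)),$$
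where $f-f(x)=\sum f_j(y_j-x_j)$. Iterating this formula yields
$$Q(f)\doteq f(x)+h\operatorname{grad}f(x)\cdot Y+h^2(\cdots).\tag{6.1}$$
In particular, $\nu\cdot Y\doteq h(\cdots)$ for normal fields $\nu$, and $[Y_j,Y_k]\doteq-i\omega_x(e_j,e_k)+h(\cdots)$.

Put $b_j=\bar Z_j\cdot Y$. Modulo $h$ times universal expressions,
$$Y_j\doteq b_j+b_j^*,\qquad[b_j,b_k]\doteq0,\qquad[b_j,b_k^*]\doteq\bar p_{jk},$$
$$N_x\doteq\sum b_j^*b_j,\qquad N_x(N_x-1)\doteq\sum(b_kb_j)^*b_kb_j .$$
Compress the last two identities by $1_{(-\infty,2]}(N_x)$. They show that the spectrum of $N_x$ lies in $[-Ch,Ch]\cup[1-Ch,\infty)$. Hence $\tilde P$ is smooth.

The proofs of Lemma 5.2, (5.4) and (5.5) now apply with $b_j,N_x,\tilde P$ in place of $a_j,N,\Pi$. They give
$$b_j\tilde P\doteq hB_j\tilde P,\qquad\tilde PA\tilde P\doteq c\tilde P,\tag{6.2}$$
with $c$ scalar and universal whenever $A$ is universal.

*Step 3: derivatives.* Put $X=(h\partial_v\tilde P)\tilde P$ and $\Lambda=[N_x,\cdot\,]$. Since $h\partial_vN_x=-v\cdot Y$, differentiating $[N_x,\tilde P]=0$ gives
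$$\tilde PX=0,\qquad\Lambda X=(1-\tilde P)(v\cdot Y)\tilde P .$$
By (5.3), $X=O(1)$. The same equation bounds $N_x^iX$ by induction, so $X$ is localized.

Decompose $v\cdot Y=\sum A_m$ as in Lemma 5.2. For $m>0$ choose a polynomial $q_m$ with $tq_m(t)\equiv1$ modulo $(t-m)^r$. Put $A_v=\sum_{m>0}q_m(\Lambda)A_m$. Then (5.3) gives
$$(h\partial_v\tilde P)\tilde P\doteq A_v\tilde P,\qquad A_v=v^{0,1}\cdot Y+h(\cdots).\tag{6.3}$$
The Berry curvature is $\tilde P[\partial_v\tilde P,\partial_w\tilde P]\tilde P$. By (6.2) and (6.3), it is a universal scalar to every order. This proves the first assertion.

An equivalence $U$ modulo $O(\hbar^\infty)$ intertwines $\tilde P,\tilde P'$ and their derivatives modulo $O(\hbar^\infty)$. The polar part of $\tilde P'U\tilde P$ is then the required $u$. For the converse, suppose that $u$ is given.

*Step 4: an almost unitary operator.* Define $(\tilde V\psi)(x)=(2\pi\hbar)^{-n/2}\tilde P_x\psi$. If $F^*$ is localized, then
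$$\|F_xF_{x'}^*\|\le C_l(1+|x-x'|/h)^{-l}\quad\text{for all }l,\tag{6.4}$$
because $(x_j-x_j')/h=Y_j(x')-Y_j(x)$. By Schur's test, $\tilde V$ satisfies (4.1).

By (5.1), $PN_xP=o(1)$, so the gap gives $P(1-\tilde P)=o(1)$. Consider $V_1=V-PG\tilde V$. It satisfies (4.1), and the kernel of $V_1V_1^*$ is uniformly $o(\hbar^{-n})$. Lemma 2.2(b) gives $V_1=o(1)$. Since $V^*V=1+o(1)$, we obtain
$$K:=\tilde V^*\tilde V\ge1-o(1).\tag{6.5}$$

Let $e_t$ be a Berry-parallel unit section along $\exp_x(thz)$, with $z$ bounded. By (6.3),
$$\dot e_t=z^{0,1}\cdot(Y(x)-tz)e_t+O(h).$$
Using (6.2), we get $\frac d{dt}\tilde P_xe_t=-\frac12t|z|^2\tilde P_xe_t+O(h)$. Therefore $\tilde P_xe_1=e^{-|z|^2/4}e_0+O(h)$.

The same holds for $Q'$, and $u$ intertwines parallel transport up to $O(\hbar^\infty)$. By (6.4) and Schur's test,
$$u^*\tilde V'\tilde V'^*u-\tilde V\tilde V^*=o(1).$$
So $K_u=\tilde V'^*u\tilde V$ satisfies $K_u^*K_u=K^2+o(1)$ and $K_uK_u^*=K'^2+o(1)$. It follows that $K_uK^{-1}$ is unitary up to $o(1)$.

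*Step 5: intertwining.* Put $s_x=u_x\tilde P_x:H\to H'$ and
$$K_u(g)=(2\pi\hbar)^{-n}\int_Mg(x)s_x\,dx,$$
so that $K_u=K_u(1)$. We claim that, for universal expressions $A,B$ and every $k$,
$$(2\pi\hbar)^{-n}\int_MA(Y')s_xB(Y)\,dx=K_u(c)+O(h^k),\tag{6.6}$$
where $c$ is a universal polynomial in $h$ with coefficients in $C^\infty(M)$.

It suffices to prove this modulo $h$ times integrals of the same form, and then iterate. Modulo such terms, (6.2) reduces the integrand to a sum of terms $g\,(b'^*)^\mu s\,b^\nu$. Modulo such terms, (6.3) and $\nabla u=O(\hbar^\infty)$ give
$$b_j'^*s\doteq h\partial_{Z_j}s,\qquad sb_j\doteq h\partial_{\bar Z_j}s .$$
If $|\mu|+|\nu|>0$, use one of these identities and integrate by parts. Each of $h\partial_vb_j$ and $h\partial_vb_j'^*$ is a scalar plus $h$ times an expression. So every resulting term has smaller $|\mu|+|\nu|$ or an extra factor $h$. Induction proves (6.6).

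Combining (6.1) and (6.6), we get
$$Q'(f)K_u=K_u(\mathcal Lf)+O(h^k),\qquad K_uQ(f)=K_u(\mathcal Rf)+O(h^k).$$
Here $\mathcal L,\mathcal R$ are universal polynomials in $h$. Their coefficients are continuous operators on $C^\infty(M)$, and their constant terms are the identity. Let $\mathcal S=\mathcal R^{-1}\mathcal L$ modulo $h^k$. Then
$$Q'(f)K_u=K_uQ(\mathcal Sf)+O(h^k).$$
By universality, the same identity holds for $Q'=Q$ and $u=1$:
$$Q(f)K=KQ(\mathcal Sf)+O(h^k).$$
Hence $K_uK^{-1}$ intertwines $Q$ and $Q'$ modulo $O(h^k)$ for every $k$. Its polar part is the required unitary. ∎

**Proof of Theorem C.** First suppose that $\tilde E$ and $\tilde E'$ have equal rank. The bundle $\operatorname{Hom}(\tilde E,\tilde E')$ has curvature $O(\hbar^\infty)$. Choose a unitary in one fibre. Transport it along fixed paths to the centres of a finite cover by balls, and then radially.

The resulting local unitaries have covariant derivative $O(\hbar^\infty)$. They agree on overlaps up to $O(\hbar^\infty)$, because $M$ is simply connected and the relevant loops bound discs of bounded area. Glue them by a partition of unity and take the polar part. Proposition 6.1 now gives the conclusion.

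It remains to show that equal dimensions imply equal ranks. By (6.5), $H$ is the closed span of the fibres $\tilde E_x$ over a countable dense set. Taking traces in (6.5) shows that $H$ is finite-dimensional if the rank is finite. So if $\dim H$ is infinite, it equals the rank.

If the ranks $r,r'$ are finite, apply the equal-rank case to $Q^{\oplus r'}$ and $Q'^{\oplus r}$. This gives $r'\dim H=r\dim H'$, so $r=r'$. ∎

## 7. Proof of Corollary D

1. By Theorem A(b), the bundle of a minimal quantization has rank one. By Theorem A(c), its first Chern class is a complete invariant. By Proposition 5.1,
$$c_1(E_{1/(k+1)})-c_1(E_{1/k})\longrightarrow[\omega]/2\pi$$
in real cohomology. Hence this class is integral.

2. On a surface of genus $g$, every unitary connection defines a holomorphic structure. If $\dim H=O(k)$, the rank $r$ is bounded. Vanishing of $H^1$ and Riemann–Roch give
$$\dim H=\deg E+r(1-g),\qquad\deg E=rk\operatorname{vol}(M)/2\pi+O(1).$$
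For large $k$, equal dimensions force equal ranks and degrees. These determine the topological type, so Theorem A(c) applies.

   On $\mathbb{CP}^n$, Theorem A lets us take $E=\mathcal O(m)$ with its standard connection. Then $\dim H=\binom{m+n}n$ determines $m$.

3. On $S^2\times S^2$, with factors of area $2\pi$, take $E=\mathcal O(k+1,k)$ and $E'=\mathcal O(k,k+1)$. By Lemma 2.3 and Proposition 5.3, both Toeplitz quantizations satisfy the axioms of [IKP]. Both spaces have dimension $(k+1)(k+2)$. The Chern classes differ, so the quantizations are inequivalent.

   On an Enriques surface, let $L$ be a positive line bundle with curvature $-i\omega$. The canonical bundle $K_M$ is flat, and $c_1(K_M)$ is a nonzero class of order two. The bundles $L^k$ and $L^k\otimes K_M$ have the same curvature, so the construction in Proposition 5.3 gives them the same star product. Their spaces of sections have equal dimension, by Riemann–Roch and Kodaira vanishing. Their integral Chern classes differ, so the quantizations are inequivalent. ∎

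The last example also shows that simple connectivity cannot be dropped from Theorem C.
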